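# Maximal regularity for degenerate elliptic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Calderón–Zygmund theorem for the $p$-Laplacean system $-\operatorname{div}(|Du|^{p-2}Du)=V$, with $p>2-1/n$. When $V$ is a vector measure, the derivative of the stress $|Du|^{p-2}Du$ lies in weak $L^1$. For $1<\gamma<\infty$, the $W^{1,\gamma}$-estimate for the stress holds for all data in $L^\gamma$ if and only if it holds for $V=0$. The admissible exponents form an interval $(1,\gamma_*)$ with $\gamma_*>2$, and $\gamma_*=\infty$ for planar equations with $p\ge2$. For $p\ge n$, which includes the conformal case, data in the Hardy space give a stress in $W^{1,1}$.

## 1. Introduction and results

We study the system
$$-\operatorname{div}a(Du)=V\quad\text{in }\Omega\subset\mathbb R^n,\qquad a(z):=|z|^{p-2}z, \tag{1.1}$$
for maps $u:\Omega\to\mathbb R^N$, where $n\ge2$ and $N\ge1$. We always assume $p>2-1/n$, the range in which solutions with measure data are Sobolev maps.

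Duzaar and Mingione [DM] proved that, for $n\ge3$, the gradient is locally bounded when $V$ belongs to the Lorentz space $L(n,1)$. They emphasized that this condition does not depend on $p$. For the Laplacean the criterion comes from two facts: the Calderón–Zygmund theorem puts $D^2u$ in the same space as $V$, and functions with gradient in $L(n,1)$ are continuous [S2]. This leads to the question whether the *stress* $\sigma:=a(Du)$ gains a full derivative, as it does for $p=2$:
$$V\in L^\gamma_{\rm loc}\quad\Longrightarrow\quad D\sigma\in L^\gamma_{\rm loc}. \tag{1.2}$$

The first order theory was developed further by Kuusi and Mingione [KM1, KM2]. The case $\gamma=2$ of (1.2) is due to Cianchi and Maz'ya, for equations [CM1] and for systems [CM2]; see also [BCDM]. For equations, estimates of fractional order below one are in [AKM] and, in the plane, in [BDW].

Very recently De Filippis, Kuusi and Mingione [DKM] proved (1.2) for $1<\gamma<2+\sigma_0$, together with the weak $L^1$ and $L\log L$ endpoints. Here $\sigma_0>0$ comes from Gehring's lemma. Their theorem covers general operators and every $p>1$, but only the scalar case $N=1$.

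We prove (1.2) and its endpoints for systems, and we characterize the exponents for which it holds. We also treat data in the Hardy space, which arise in conformally invariant problems. The characterization and the Hardy space estimate appear to be new even for $N=1$.

### 1.1. Results

For a ball $B$ we write $(g)_B$ for the average of $g$, and
$$\|g\|_{t,B}:=\Big(\frac1{|B|}\int_B|g|^t\,dx\Big)^{1/t},\qquad \kappa:=\max\Big\{1,\frac1{p-1}\Big\}.$$
The assumption on $p$ means that $\kappa<n':=n/(n-1)\le2$. We also use the sharp maximal function of order one [DS]:
$$X(g,B_r):=\frac1r\|g-(g)_{B_r}\|_{1,B_r},\qquad g^\#_R(x):=\sup_{0<r\le R}X(g,B_r(x)).$$

Let $V$ be a Radon measure. A map $u\in W^{1,\max\{1,p-1\}}_{\rm loc}$ is a *SOLA* (solution obtained as limit of approximations) of (1.1) if the following holds on every ball $B\Subset\Omega$. There are weak solutions $u_h\in W^{1,p}(B)$, with data $V_h\in C^\infty(\overline B)$, such that

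- $u_h\to u$ in $W^{1,\max\{1,p-1\}}(B)$;
- $V_h\rightharpoonup V$ as measures, and $\limsup_h\int_B|V_h|\le|V|(\overline B)$;
- $V_h\to V$ in $L^1(B)$ when $V\in L^1_{\rm loc}$.

This is the usual notion [KM2, DKM]. It includes all weak solutions in $W^{1,p}_{\rm loc}$; see Section 5.

**Theorem 1.1** (Measure data). *Let $u$ be a SOLA of (1.1) and let $B_{4R}\Subset\Omega$. There is $c=c(n,N,p)$ such that*
$$\sup_{\lambda>0}\lambda\,|\{x\in B_R:\sigma_R^\#(x)>\lambda\}|\le c|V|(\overline{B_{4R}})+cR^{n-1}\|\sigma\|_{\kappa,B_{4R}}. \tag{1.3}$$
*In particular $\sigma$ is approximately differentiable almost everywhere, and its approximate gradient is locally in weak $L^1$. If $V\in L\log L$ locally, then $\sigma\in W^{1,1}_{\rm loc}$.*

A map $v$ is *$p$-harmonic* if it is a weak solution of (1.1) with $V=0$. We denote its stress by $\tau:=a(Dv)$. Let $\gamma_*$ and $s_*$ be the suprema of those $\gamma\ge1$ and $s\in(0,1)$ for which, respectively,
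$$\|D\tau\|_{L^\gamma(B_{1/2})}\le c\sup_{B_1}|\tau|,\qquad [\tau]_{C^{0,s}(B_{1/2})}\le c\sup_{B_1}|\tau| \tag{1.4}$$
holds for all $p$-harmonic maps in $B_1$, with $c$ independent of $v$. Both numbers depend only on $n,N,p$, and $s_*>0$ by Uhlenbeck's theorem.

**Theorem 1.2** (Calderón–Zygmund theorem). *We have $\gamma_*>2$. For $1<\gamma<\infty$ the following are equivalent.*

(i) *There is $c=c(n,N,p,\gamma)$ such that every SOLA with $V\in L^\gamma_{\rm loc}$ satisfies $\sigma\in W^{1,\gamma}_{\rm loc}$ and*
$$\|D\sigma\|_{\gamma,B_R}\le c\|V\|_{\gamma,B_{4R}}+\frac cR\|\sigma\|_{\kappa,B_{4R}}\qquad\text{whenever }B_{4R}\Subset\Omega. \tag{1.5}$$

(ii) *The same statement holds when $V=0$.*

(iii) *$\gamma<\gamma_*$.*

*For such $\gamma$ and $0<\nu\le\infty$, if $V\in L(\gamma,\nu)$ locally, then $D\sigma\in L(\gamma,\nu)$ locally.*

**Theorem 1.3** (The range of exponents). *With the convention $1/0=\infty$,*
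$$\frac{2-\kappa s_*}{1-s_*}\le\gamma_*\le\frac n{1-s_*},$$
*and $\gamma_*=2/(1-s_*)$ when $n=2$, $N=1$. For $p\ge2$, we have $\gamma_*=\infty$ if and only if $p$-harmonic maps satisfy*
$$[Dv]_{C^{0,\alpha}(B_{1/2})}\le c(\alpha)\sup_{B_1}|Dv|\qquad\text{for every }\alpha<\frac1{p-1}. \tag{1.6}$$
*In particular, (1.5) holds for every $1<\gamma<\infty$ when $n=2$, $N=1$ and $p\ge2$.*

**Theorem 1.4** (Hardy space data). *Let $p\ge n$, and let $u\in W^{1,p}_{\rm loc}(\Omega,\mathbb R^N)$ be a weak solution of (1.1) with $V\in\mathcal H^1(\mathbb R^n,\mathbb R^N)$. Then $\sigma\in W^{1,1}_{\rm loc}$. Moreover, for $B_{4R}\Subset\Omega$ and $c=c(n,N,p)$,*
$$\int_{B_R}|D\sigma|\,dx\le c\|V\|_{\mathcal H^1}+\frac cR\int_{B_{4R}}|\sigma|\,dx .$$

**Remark 1.1** (The Lorentz criterion). Suppose $\gamma_*>n$, which is always true for $n=2$. Then $V\in L(n,1)$ gives $D\sigma\in L(n,1)$. The criterion of [DM, KM1] thus follows from Stein's theorem, exactly as for the Laplacean.

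**Remark 1.2** (The $C^{p'}$ conjecture). The conjecture asserts that, for $p>2$, bounded data give $C^{1,1/(p-1)}$-estimates. It implies (1.6), and therefore (1.5) for every $\gamma$. For equations it was proved in the plane in [ATU], and recently in all dimensions for $p$ close to $2$ in [LL]; see also [MWZ] for large $p$. The last two preprints are not used in our proofs. For $p<2$, planar examples give $\gamma_*<\infty$; see [DKM, Remark 1.7].

**Remark 1.3** (The conformal case). By [CLMS], Theorem 1.4 applies to $n$-Laplacean systems whose right hand side is a sum of Jacobians of $W^{1,n}$-maps. It gives $\sigma\in L(n',1)$, that is $Du\in L(n,n-1)$, locally. For $n=2$ this is the classical compensation result. For $n\ge3$, Hardy space data do not force continuity of $u$ [F], and neither do antisymmetric potentials in $L^n$ [MS, Sc].

### 1.2. Technical novelties

We do not use the obstacle-type comparison of [DKM]. We start instead from the classical distinction between degenerate scales, at which the oscillation of $\sigma$ is comparable to its size, and non-degenerate ones (see [KM2]). The two kinds of scale are treated in a new way.

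At non-degenerate scales we linearize at the value $Du(x)$ itself. The datum then enters through a maximal singular integral, which preserves its cancellations. The linearization error is superlinear. It is controlled by a small multiple of a maximal function of $\sigma^\#$ with exponent *below one*, so it can be absorbed even in weak $L^1$.

Degenerate scales are counted. When the datum is small, $p$-harmonic approximation shows that their total weight decreases geometrically; this step is in the spirit of [CP]. The datum can restart the process infinitely often. However, on a cube where this happens $|\sigma|$ is comparable to the side length times an average of the datum. The restarts at a given level therefore occupy essentially disjoint sets, and can be summed.

## 2. Preliminaries

Constants $c$ depend on $n,N,p$ and on the exponents that have been fixed. We write $\alpha B$ for the ball concentric with $B$ and with $\alpha$ times its radius. The uncentered maximal operator is $M$, and $M_tg:=M(|g|^t)^{1/t}$. We set
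$$S(g,B):=\|g\|_{\kappa,B},\qquad E(g,B):=\|g-(g)_B\|_{\kappa,B},$$
and we fix exponents
$$\kappa<q_0<q<n',\qquad t:=\frac{nq}{n+q}<1,\qquad\beta:=q_0-1>0 .$$
The regularity facts (A1)–(A4) are collected in the Appendix.

**Lemma 2.1** ([G, Chapter 6]). *Let $\phi:[\rho_0,\rho_1]\to[0,\infty)$ be bounded, and assume $\phi(\rho)\le\frac12\phi(\rho')+C(\rho'-\rho)^{-k}$ whenever $\rho<\rho'$. Then $\phi(\rho_0)\le c(k)C(\rho_1-\rho_0)^{-k}$.*

At Lebesgue points, telescoping gives $|g(x)-(g)_{B_r(x)}|\le crg_R^\#(x)$ for $r\le R$. Hence
$$|g(x)-g(y)|\le c|x-y|\big(g_R^\#(x)+g_R^\#(y)\big)\qquad\text{if }|x-y|\le R/2. \tag{2.1}$$
If $g^\#_R$ is finite almost everywhere, it follows that $g$ is approximately differentiable almost everywhere, with $|Dg|\le cg_R^\#$. If $g_R^\#$ is integrable, then $g\in W^{1,1}$ [H1]. The next lemma is a form of Hajłasz's Sobolev inequality [H2].

**Lemma 2.2.** *If $B=B_r(x)$ and $4r\le R$, then $\|g-(g)_B\|_{q,B}\le cr\|g_R^\#\|_{t,3B}$.*

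*Proof.* Put $f:=g_R^\#$, $A:=\|f\|_{t,3B}$ and $r_j:=2^{1-j}r$. Let $y\in B$ be a Lebesgue point. We have $X(g,B_{r_j}(y))\le cf(z)$ for every $z\in B_{r_j}(y)\subset3B$. Therefore
$$|g(y)-(g)_B|\le c\sum_{j\ge0}r_jX(g,B_{r_j}(y))\le cr\sum_{j\ge0}2^{-j}\min\{f(y),2^{jn/t}A\}\le crf(y)^{1-t/n}A^{t/n}.$$
Raise this to the power $q$ and average, using $q(1-t/n)=t$. ∎

### 2.1. Linear systems

For $e\in\mathbb R^{Nn}$ with $|e|\le1$, let $\mathcal A_ez:=z+(p-2)\langle e,z\rangle e$. These tensors are uniformly positive definite, and $\partial a(\xi)=|\xi|^{p-2}\mathcal A_{\xi/|\xi|}$.

Let $\Gamma_e$ be the fundamental matrix of $-\operatorname{div}(\mathcal A_eD\,\cdot)$. The kernel $D\Gamma_e$ is homogeneous of degree $1-n$, and all its derivatives are bounded on the unit sphere uniformly in $e$. The kernel $D^2\Gamma_e$ has zero mean on spheres. For $V\in L^1(\mathbb R^n)$ and $1\le\nu<n'$ put
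$$G_e:=D\Gamma_e*V,\qquad \mathbf P_\nu V(x):=\sup_{|e|\le1}\,\sup_{r>0}\frac1r\|G_e-(G_e)_{B_r(x)}\|_{\nu,B_r(x)} .$$

**Lemma 2.3.** *The sublinear operator $\mathbf P_\nu$ is of weak type $(1,1)$. It is bounded on $L^\gamma$ for $1<\gamma<\infty$, and from $\mathcal H^1$ to $L^1$.*

*Proof.* Let
$$\mathbf TV(x):=\sup_{e,r}\Big|\int_{|x-y|>r}D^2\Gamma_e(x-y)V(y)\,dy\Big|.$$
As in [CZ], expand $D^2\Gamma_e$ in spherical harmonics, enumerated by increasing degree. The coefficients decay faster than any power of the index, uniformly in $e$, while the $C^1$-norms of the harmonics grow polynomially. Thus $\mathbf TV\le c\sum_jj^{-4}T_j^*V$, where the $T_j^*$ are maximal singular integrals with uniformly bounded $L^\gamma$ and weak $(1,1)$ norms [S1, Chapter II]. So $\mathbf T$ is bounded on $L^\gamma$. It is of weak type $(1,1)$ because
$$\Big\{\sum_j j^{-4}T^*_jV>\lambda\Big\}\subset\bigcup_j\{T^*_jV>j^2\lambda/2\}.$$

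Given $B=B_r(x)$, split $V=V1_{2B}+V1_{\mathbb R^n\setminus2B}$ and, accordingly, $G_e=G'+G''$. Minkowski's inequality and $\nu<n'$ give $\|G'\|_{\nu,B}\le crMV(x)$. For $y\in B$,
$$|DG''(y)|\le|DG''(x)|+cr\int_{|x-z|>2r}\frac{|V(z)|}{|x-z|^{n+1}}\,dz\le\mathbf TV(x)+cMV(x).$$
Hence $\mathbf P_\nu V\le c(\mathbf TV+MV)$, which proves the first two assertions.

For the last one we may take $\nu>1$, and it suffices to consider an atom. So let $V$ have mean zero and support in $B_\varrho(0)$, with $|V|\le\varrho^{-n}$. The $L^2$-bound gives $\int_{B_{4\varrho}}\mathbf P_\nu V\le c$. Moreover $|G_e(y)|\le c\varrho(\varrho+|y|)^{-n}$, and $|DG_e(y)|\le c\varrho|y|^{-n-1}$ for $|y|\ge2\varrho$. For $|x|\ge4\varrho$, use the second bound when $r\le|x|/2$ and the first when $r>|x|/2$. This gives
$$\mathbf P_\nu V(x)\le c\varrho|x|^{-n-1}+c\varrho^{1-n+n/\nu}|x|^{-1-n/\nu}.$$
Since $\nu<n'$, the integral of this function over $\{|x|\ge4\varrho\}$ is at most $c$. ∎

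**Lemma 2.4.** *Let $w\in W^{1,1}(B_\varrho(x))$ solve $-\operatorname{div}(\mathcal A_eDw)=V+\operatorname{div}\mathcal R$. Assume that*
$$\|\mathcal R\|_{q/q_0,B_r(x)}\le Lr(r/\varrho)^\beta\qquad\text{for }0<r\le\varrho .$$
*Then, for $0<r\le\varrho$,*
$$X(Dw,B_r(x))\le c\big[X(Dw,B_\varrho(x))+\mathbf P_1V(x)+L\big].$$

*Proof.* All balls are centered at $x$. Write $Dw=G_e+g_1+g_2$, where $g_1:=D\Gamma_e*\operatorname{div}(\mathcal R1_{B_\varrho})$. By definition, $X(G_e,B_r)\le\mathbf P_1V(x)$.

To estimate $g_1$ on $B_r$, split $\mathcal R$ into its parts inside and outside $B_{2r}$. By the Calderón–Zygmund theorem in $L^{q/q_0}$, the first part contributes a function whose $\|\cdot\|_{1,B_r}$-norm is at most $cLr$. The second contributes a function whose gradient on $B_r$ is bounded by
$$c\int_{B_\varrho\setminus B_{2r}}\frac{|\mathcal R(z)|}{|x-z|^{n+1}}\,dz\le cL\sum_{j\ge0}2^{-j\beta}\le cL .$$
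Thus $X(g_1,B_r)\le cL$.

Finally, $g_2$ is the gradient of a solution of the homogeneous system with constant coefficients in $B_\varrho$. Interior estimates give $X(g_2,B_r)\le cX(g_2,B_\varrho)$. The three bounds together prove the lemma. ∎

### 2.2. $p$-harmonic approximation

We use two known results.

**Theorem 2.1** (Kuusi and Mingione [KM2, Theorem 4.1]). *Let $2-1/n<p<n$, $1<\ell<n'(p-1)$, $C\ge1$ and $\varepsilon>0$. There is $\delta>0$ with the following property. Suppose $u\in W^{1,p}(B_1,\mathbb R^N)$ satisfies $\|u\|_{1,B_1}\le C$ and*
$$\Big|\int_{B_1}\langle a(Du),D\varphi\rangle\,dx\Big|\le\delta\|\varphi\|_{L^\infty}\qquad\text{for all }\varphi\in W^{1,p}_0\cap L^\infty .$$
*Then there is a $p$-harmonic map $v$ in $B_{1/2}$ with $\|Du-Dv\|_{\ell,B_{1/2}}\le\varepsilon$.*

**Theorem 2.2** (Iwaniec and Sbordone [IS, Theorem 3]). *Let $w\in W_0^{1,p-\delta}(B_1,\mathbb R^N)$, with $\delta>0$ small. Then $|Dw|^{-\delta}Dw=D\varphi+H$, where $\varphi\in W^{1,(p-\delta)/(1-\delta)}_0$ and*
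$$\|H\|_{L^{(p-\delta)/(1-\delta)}}\le c\,\delta\|Dw\|_{L^{p-\delta}}^{1-\delta},$$
*with $c$ independent of $\delta$.*

We measure the datum on a ball $B$ of radius $r$ in one of two ways:
$$\text{(M)}\quad m(B):=\|V\|_{1,B};\qquad\qquad\text{(H)}\quad m(B):=\frac1r\|G_0-(G_0)_B\|_{\bar q,B}.$$
Case (H) is used only for $p\ge n$. The exponent $\bar q$ is provided by the next lemma.

**Lemma 2.5.** *In either case, for every $\varepsilon\in(0,1)$ there are $\delta\in(0,1)$, $\bar q\in(\kappa,n')$ and $c$ with the following property. Let $V\in L^1\cap L^\infty(\mathbb R^n)$, and let $u\in W^{1,p}(B)$ solve (1.1) in $B=B_r$. If $S(\sigma,B)\le\Lambda$ and $r\,m(B)\le\delta\Lambda$ for some $\Lambda>0$, then there is a $p$-harmonic map $v$ in $\frac12B$ such that*
$$\|\sigma-a(Dv)\|_{\kappa,\frac12B}\le\varepsilon\Lambda,\qquad\|\sigma\|_{\bar q,\frac14B}\le c\Lambda . \tag{2.2}$$

*Proof.* By scaling, assume $B=B_1$, $\Lambda=1$ and $(u)_B=0$.

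*The case $p<n$.* Poincaré's inequality gives $\|u\|_{1,B}\le c$. Apply Theorem 2.1 with $\ell=q(p-1)$, and take $\bar q=q$. The first inequality in (2.2) follows from $|a(z_1)-a(z_2)|\le c|z_1-z_2|^{p-1}$ if $p\le2$. If $p>2$, it follows from Hölder's inequality and $|a(z_1)-a(z_2)|\le c(|z_1|+|z_2|)^{p-2}|z_1-z_2|$. The second inequality follows because $|Dv|\le c$ in $\frac14B$, by (A1).

*The case $p\ge n$.* Here $\kappa=1$, and we adapt the method of [IS]. In case (H) let $G:=G_0-(G_0)_B$. In case (M) let $G:=D\Gamma_0*(V1_B)$, so that $\|G\|_{\bar q,B}\le c(\bar q)m(B)$. In both cases $\operatorname{div}(\sigma-G)=0$ in $B$. It is therefore enough to prove (2.2) when $\delta$ is small and
$$\bar q=\frac{p-\delta}{p-1},\qquad\|G\|_{\bar q,B}\le\delta .$$
The constants below do not depend on $\delta$.

Let $\frac12\le\rho<\rho'\le1$. Take a standard cut-off function $\zeta\in C_0^\infty(B_{\rho'})$ equal to $1$ on $B_\rho$. Put $\bar u:=u-(u)_{B_{\rho'}}$ and
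$$J:=a(D(\zeta\bar u))-\zeta^{p-1}\sigma,\qquad h:=(\sigma-G)D(\zeta^{p-1}).$$
Let $v\in W_0^{1,p}(B)$ solve $\operatorname{div}a(Dv)=\operatorname{div}J+h$. Since $J$ and $h$ vanish on $B_\rho$, the map $v$ is $p$-harmonic there. We have
$$|J|\le c(|Du|+|\bar u||D\zeta|)^{p-2}|\bar u||D\zeta|.$$
Fix $q_1\in(1,p')$ sufficiently close to $p'$, and take $\delta$ so small that $\bar q\ge q_2:=(q_1+p')/2$. The Hölder and Sobolev–Poincaré inequalities, together with $L^{q_1}\subset W^{-1,p'}$, give
$$\|Dv\|_{L^p}^{p-1}\le c\|J\|_{L^{p'}}+c\|h\|_{L^{q_1}}\le c(\rho'-\rho)^{1-p}\big(\|\sigma\|_{L^{q_1}(B_{\rho'})}+1\big). \tag{2.3}$$

Put $w:=\zeta\bar u-v$. Then
$$\operatorname{div}\big(a(D(\zeta\bar u))-a(Dv)-\zeta^{p-1}G\big)=0.$$
Test this identity with the map $\varphi$ of Theorem 2.2, noting that $(p-\delta)/(1-\delta)=\bar q'>p$. Since $\langle a(z_1)-a(z_2),z_1-z_2\rangle\ge c^{-1}|z_1-z_2|^p$, we obtain
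$$\|Dw\|_{L^{p-\delta}}^{p-\delta}\le c\|Dw\|_{L^{p-\delta}}^{1-\delta}\Big[\|G\|_{L^{\bar q}}+\delta\big(\|Dw\|_{L^{p-\delta}}+\|Dv\|_{L^{p-\delta}}\big)^{p-1}\Big].$$
For small $\delta$ this yields
$$\|Dw\|_{L^{p-\delta}}^{p-1}\le c\delta\big(1+\|Dv\|_{L^p}^{p-1}\big). \tag{2.4}$$

On $B_\rho$ we have $Du=Dw+Dv$. So $\|\sigma\|_{L^{\bar q}(B_\rho)}$ is bounded by a constant times the right hand side of (2.3). Interpolate $L^{q_1}$ between $L^1$ and $L^{q_2}$, and apply Young's inequality and Lemma 2.1. This gives $\|\sigma\|_{L^{\bar q}(B_{3/4})}\le c$, which is the second inequality in (2.2). Now choose $\rho=\frac12$ and $\rho'=\frac34$. From (2.3) and (2.4) we get
$$\|\sigma-a(Dv)\|_{1,\frac12B}\le c\delta^{1/(p-1)},$$
which is at most $\varepsilon$ for small $\delta$. ∎

## 3. Degenerate cubes of $p$-harmonic maps

We first prove a weighted second derivative estimate of a well-known type; compare [DaS, CM2]. Call $\vartheta\in(0,2)$ *admissible* if $\vartheta>\kappa$, or if $n=2$ and $N=1$.

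**Lemma 3.1.** *Let $\vartheta$ be admissible, and let $v$ be $p$-harmonic in $B_1$ with $|\tau|\le1$. Then $W:=|\tau|^{\vartheta/2-1}\tau$ satisfies $\|DW\|_{L^2(B_{3/4})}\le c(\vartheta)$. In particular $\|D\tau\|_{L^2(B_{3/4})}\le c$.*

*Proof.* Put $g:=|Dv|$, $e:=Dv/g$ and $b:=\vartheta(p-1)-p$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, non-decreasing and zero near $0$, and let $\zeta$ be a cut-off function. By (A1), $v$ is smooth where $g>0$. Differentiate the system in $x_k$, test with $\zeta^2\chi(g)g^bD_kv$, and sum over $k$. The term containing $\chi'$ is
$$\zeta^2\chi'(g)g^{p-1+b}\big(|Dg|^2+(p-2)|eDg|^2\big),$$
which is non-negative because $|eDg|\le|Dg|$. Dropping it gives
$$\int\zeta^2\chi(g)g^{p-2+b}\,\mathcal I\,dx\le c\int\zeta|D\zeta|\chi(g)g^{p-1+b}|D^2v|\,dx,$$
where
$$\mathcal I:=|D^2v|^2+(p-2+b)|Dg|^2+b(p-2)|eDg|^2 .$$

We claim that $\mathcal I\ge c^{-1}|D^2v|^2$. Recall that $|Dg|\le|D^2v|$.

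- If $p\ge2$ and $\vartheta>1$, then $b>-1$ and $\mathcal I\ge\min\{1,(1+b)(p-1)\}|D^2v|^2$.
- If $p<2$ and $\kappa<\vartheta<2$, then $1-p<b<0$ and $\mathcal I\ge(p-1+b)|D^2v|^2$.
- If $n=2$ and $N=1$, use the frame $(e,e^\perp)$. The equation reads $v_{22}=-(p-1)v_{11}$, and so $\mathcal I=(p+b)\big((p-1)v_{11}^2+v_{12}^2\big)$, with $p+b>0$.

Apply Young's inequality and let $\chi\uparrow1$. This bounds $\int_{B_{3/4}\cap\{g>0\}}|DW|^2$. The map $W$ is continuous, and smooth where it does not vanish. Truncating $|W|$ near zero therefore shows that $W\in W^{1,2}(B_{3/4})$, with the same bound. Finally, $\tau$ is a locally Lipschitz function of $W$. ∎

To each dyadic cube $Q$ we attach the concentric ball $B_Q$ of radius $r_Q:=32\operatorname{diam}Q$. If $Q\subset P$, then $B_Q\subset B_P$. For $\theta=2^{-k}$ with $k\ge5$, the *children* of $Q$ are the dyadic cubes $Q'\subset Q$ with $r_{Q'}=\theta r_Q$. They satisfy $B_{Q'}\subset\frac1{16}B_Q$, and their balls have overlap at most $c(n)$.

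We put $Y(g,Q):=S(g,B_Q)/r_Q$, and we say that $Q$ is *$\eta$-degenerate for $g$* if
$$E(g,B_Q)\ge\eta\,S(g,B_Q).$$
We call $\gamma>1$ a *packing exponent* if, for each $\eta>0$,
$$\Sigma_\gamma:=\frac1{|Q|}\sum_{\substack{Q'\text{ child of }Q\\ \eta\text{-degenerate for }\tau}}|Q'|\,\big(r_QY(\tau,Q')\big)^\gamma\longrightarrow0\qquad\text{as }\theta\to0,$$
uniformly over all $p$-harmonic maps in $\frac14B_Q$ with $|\tau|\le1$.

**Lemma 3.2.** (a) *Let $\vartheta$ be admissible. Let $0<s<s_*$, or let $p\ge2$, $0<s<1$, and assume (1.6). Then every*
$$1<\gamma<\frac{2-s\vartheta}{1-s}$$
*is a packing exponent. In particular, $2$ and some larger exponents are packing exponents.*

(b) *Every $\gamma\in(1,\gamma_*)$ is a packing exponent.*

*Proof.* Scale so that $r_Q=1$. Constants may depend on $\eta$. Let $Q'$ be a degenerate child, and write $B':=B_{Q'}$ and $S:=S(\tau,B')$.

(a) We first show that
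$$S\le c\theta^s. \tag{3.1}$$
If $s<s_*$, this follows from $\eta S\le\operatorname{osc}_{B'}\tau$ and (1.4). Under (1.6), take $\alpha=s/(p-1)$ and $L:=\sup_{B'}|Dv|$. Then
$$L^{p-1}\le(1+1/\eta)\operatorname{osc}_{B'}\tau\le cL^{p-2}\theta^\alpha,$$
and (3.1) follows again.

Next let $W$ be as in Lemma 3.1, and put $\nu:=2\kappa/\vartheta$ and $A:=\|W-(W)_{B'}\|_{\nu,B'}$. Either $\nu<2$ or $n=2$, so $A\le c\theta\|DW\|_{2,B'}$. We have $\tau=|W|^{2/\vartheta-1}W$ and $|(W)_{B'}|\le S^{\vartheta/2}$. Hence
$$\eta S\le E(\tau,B')\le c\big(S^{1-\vartheta/2}A+A^{2/\vartheta}\big),$$
which gives $S^\vartheta\le cA^2\le c\theta^2\|DW\|_{2,B'}^2$. Sum over the degenerate children, using Lemma 3.1 and (3.1). For $\gamma\ge\vartheta$ we obtain
$$\Sigma_\gamma\le c\,\theta^{2-\gamma+s(\gamma-\vartheta)}.$$
The exponent of $\theta$ is positive in the stated range. Smaller values of $\gamma$ follow by Hölder's inequality. The range extends beyond $2$ because $\vartheta<2$ and $s>0$.

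(b) By (a) we may assume $2<\gamma<\gamma_1<\gamma_*$. Poincaré's inequality gives $S\le c\theta\|D\tau\|_{\gamma_1,B'}$, so $\Sigma_{\gamma_1}\le c$ by (1.4). Since $\Sigma_2\to0$, Hölder's inequality gives $\Sigma_\gamma\to0$. ∎

## 4. A priori estimates for Theorems 1.1–1.4

In this section $u\in W^{1,p}(B_4)$ solves (1.1) in $B_4$, and $V\in L^1\cap L^\infty(\mathbb R^n)$ is smooth in $B_4$. Put
$$f:=\sigma_1^\#\quad\text{on }B_2,\qquad K:=\|\sigma\|_{\kappa,B_4}.$$
By (A3) and Poincaré's inequality, $f\le cM(|D\sigma|1_{B_3})\in L^2$. We use this fact only to know that certain quantities are finite.

Fix a packing exponent $\gamma$. Let $\mathcal Q$ be the family of dyadic cubes that meet $B_2$ and have $r_Q\le1$; their balls lie in $B_4$. From now on $Y(Q):=Y(\sigma,Q)$, and "degenerate" means $\eta$-degenerate for $\sigma$. For $x\in B_2$ define
$$\mathbf Y(x):=\sup\{Y(Q):x\in Q\in\mathcal Q,\ Q\text{ degenerate}\},\qquad\sup\emptyset:=0 .$$

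*Step 1: A pointwise inequality.*

**Lemma 4.1.** *Let $0<\omega<1$, $0<\eta\le\omega^{1+\beta}$ and $1\le\rho<\rho'\le2$. Almost everywhere in $B_\rho$,*
$$f\le c_1\Big[\mathbf P_1V+\mathbf Y+\omega^\beta M_t(f1_{B_{\rho'}})+(\rho'-\rho)^{-n-1}K\Big], \tag{4.1}$$
*where $c_1$ depends only on $n,N,p$.*

*Proof.* Let $x\in B_\rho$ be a Lebesgue point of $\sigma$ at which
$$f(x)\le F:=M_t(f1_{B_{\rho'}})(x)<\infty .$$
Almost every point has these properties, and we may assume $F>0$. All balls $B_r$ below are centered at $x$. Put $\sigma_0:=\sigma(x)$ and $d:=(\rho'-\rho)/20$. By Lemma 2.2,
$$\|\sigma-\sigma_0\|_{q,B_r}\le crF\qquad\text{for }r\le5d. \tag{4.2}$$
We separate the scales at the radius
$$\varrho:=\min\{d,\ \omega|\sigma_0|/F\}.$$

*Radii $r\ge\varrho$.* If $d\le r\le1$, then $X(\sigma,B_r)\le cd^{-n-1}K$. Suppose instead that $\varrho\le r<d$, so that $|\sigma_0|\le rF/\omega$. Choose $Q\in\mathcal Q$ containing $x$ with $2r\le r_Q<4r$. Then $B_r\subset B_Q\subset B_{5r}$, and (4.2) gives
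$$X(\sigma,B_r)\le\frac{cE(\sigma,B_Q)}{r_Q},\qquad Y(Q)\le\frac{cF}{\omega}.$$
If $Q$ is degenerate, then $X(\sigma,B_r)\le cY(Q)\le c\mathbf Y(x)$. If it is not, then $X(\sigma,B_r)\le c\eta F/\omega\le c\omega^\beta F$. In all cases
$$X(\sigma,B_r)\le c\big[\mathbf Y(x)+\omega^\beta F+d^{-n-1}K\big]\qquad\text{for }\varrho\le r\le1,\ r>0. \tag{4.3}$$

*Radii $r<\varrho$.* Now $\sigma_0\ne0$. Put $\xi:=a^{-1}(\sigma_0)$, $e:=\xi/|\xi|$ and $w(y):=|\xi|^{p-2}(u(y)-\xi y)$. Define $\mathcal R$ by
$$\sigma-\sigma_0=\mathcal A_eDw+\mathcal R . \tag{4.4}$$
Then $-\operatorname{div}(\mathcal A_eDw)=V+\operatorname{div}\mathcal R$. We claim that
$$|\mathcal R|\le c|\sigma_0|^{-\beta}|\sigma-\sigma_0|^{q_0}. \tag{4.5}$$
By homogeneity we may assume $|\sigma_0|=1$. Then
$$\mathcal R=\sigma-\sigma_0-\partial a(\xi)\big(a^{-1}(\sigma)-a^{-1}(\sigma_0)\big).$$
If $|\sigma-\sigma_0|\le1/2$, Taylor's formula gives $|\mathcal R|\le c|\sigma-\sigma_0|^2$. Otherwise $|\mathcal R|\le c|\sigma-\sigma_0|^\kappa$. Since $\kappa<q_0<2$, the claim follows.

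By (4.2), (4.5) and the definition of $\varrho$,
$$\|\mathcal R\|_{q/q_0,B_r}\le crF\Big(\frac{rF}{|\sigma_0|}\Big)^\beta\le c\,\omega^\beta F\,r\Big(\frac r\varrho\Big)^\beta\qquad\text{for }r\le\varrho .$$
Apply Lemma 2.4 with $L=c\omega^\beta F$. The tensor $\mathcal A_e$ is uniformly invertible, so (4.4) allows us to pass between $Dw$ and $\sigma$ with an error $cL$. We obtain
$$X(\sigma,B_r)\le c\big[X(\sigma,B_\varrho)+\mathbf P_1V(x)+\omega^\beta F\big]\qquad\text{for }r\le\varrho .$$
Together with (4.3), this proves (4.1). ∎

*Step 2: Decay across one generation.* Let $\eta_1\in(0,1)$ be the constant in (A2), and put $\eta_0:=2^{-n-2}\eta_1$. Steps 2 and 3 hold in both cases (M) and (H).

**Lemma 4.2.** *For each $\eta\in(0,\eta_0]$ there are $\theta$ and $\varepsilon$ such that the following holds, with $\delta$ and $\bar q$ given by Lemma 2.5. If $Q\in\mathcal Q$ and $m(B_Q)<\delta Y(Q)$, then*
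$$\sum_{Q'\text{ degenerate child of }Q}|Q'|Y(Q')^\gamma\le\frac12|Q|Y(Q)^\gamma . \tag{4.6}$$
*If in addition $Q$ is not degenerate, then none of its children is degenerate.*

*Proof.* Scale so that $r_Q=S(\sigma,B_Q)=1$. Let $\tau$ be the stress of the $p$-harmonic map given by Lemma 2.5. By (A1), $\tau$ and its $C^{0,s_0}$-seminorm are bounded by $c$ on $\frac14B_Q$. For each child $Q'$,
$$\|\sigma-\tau\|_{\kappa,B_{Q'}}\le\varepsilon':=\theta^{-n}\varepsilon .$$

Consider first the degenerate children with $S(\sigma,B_{Q'})>8\varepsilon'/\eta$. Each of them is $\eta/2$-degenerate for $\tau$ and satisfies $Y(Q')\le2Y(\tau,Q')$. Since $\gamma$ is a packing exponent, they contribute at most $|Q|/4$ to (4.6) when $\theta$ is small. Fix such a $\theta$, so small that also
$$\operatorname{osc}_{B_{Q'}}\tau\le c\theta^{s_0}\le\eta/32.$$
The remaining children contribute at most $|Q|\big(8\varepsilon'/(\eta\theta)\big)^\gamma$. Choose $\varepsilon\le\eta_1/4$ so that this is at most $|Q|/4$ and $\varepsilon'\le\eta/64$. This proves (4.6).

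Suppose that $Q$ is not degenerate, and let $z:=(\sigma)_{B_Q}$. Then $|z|\ge1/2$ and
$$\|\tau-z\|_{\kappa,\frac12B_Q}\le2^n\eta+\varepsilon\le\eta_1|z|.$$
By (A2), $|\tau|\ge1/4$ on $\frac18B_Q$. So each child satisfies $S(\sigma,B_{Q'})\ge1/8$ and $E(\sigma,B_{Q'})\le\eta/32+2\varepsilon'\le\eta/16$. Hence it is not degenerate. ∎

*Step 3: Summation over all generations.* Put $\mathbf M(x):=\sup_{B\ni x}m(B)$.

**Lemma 4.3.** *For $\eta\le\eta_0$ and every $\lambda>0$,*
$$\lambda^\gamma|\{x\in B_2:\mathbf Y(x)>\lambda\}|\le c(\eta)\Big(\int_{B_4}\min\{\mathbf M,\lambda\}^\gamma dx+K^\gamma\Big). \tag{4.7}$$

*Proof.* The parameters $\theta,\delta,\bar q$ are those of Lemma 4.2, and constants may depend on them. For $Q\in\mathcal Q$ put
$$m^*(Q):=\max\{m(B_P):Q\subset P\in\mathcal Q\}.$$
Then $m^*(Q)\le\mathbf M$ on $B_Q$. Call $Q$ *free* if $m^*(Q)<\delta Y(Q)$. Let $\mathcal F$ be the family of free degenerate cubes with $m^*(Q)\le\lambda$, and write $\mathsf S(\mathcal G):=\sum_{Q\in\mathcal G}|Q|Y(Q)^\gamma$ for any family $\mathcal G$.

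Suppose $\mathbf Y(x)>\lambda$ and $\mathbf M(x)\le\delta\lambda$. Then $x$ lies in a cube of $\mathcal F$ with $Y(Q)>\lambda$. The measure of $B_2\cap\{\mathbf M>\delta\lambda\}$ is controlled by Chebyshev's inequality. So it suffices to bound $\mathsf S(\mathcal F)$ by the right hand side of (4.7).

Let $\hat Q$ denote the cube of which $Q$ is a child. We split $\mathcal F$ into three families:

- $\mathcal F_0$, where $\hat Q\notin\mathcal Q$;
- $\mathcal F_1$, where $\hat Q\in\mathcal Q$ is free;
- $\mathcal F_2$, where $\hat Q\in\mathcal Q$ is not free.

Cubes of $\mathcal F_0$ have $r_Q>\theta$, so $\mathsf S(\mathcal F_0)\le cK^\gamma$. If $Q\in\mathcal F_1$, then $\hat Q$ is degenerate by Lemma 4.2, and $m^*(\hat Q)\le\lambda$. Thus $\hat Q\in\mathcal F$. Apply (4.6) to finitely many generations, absorb the resulting term, and let the number of generations tend to infinity. This gives
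$$\mathsf S(\mathcal F)\le cK^\gamma+2\,\mathsf S(\mathcal F_2). \tag{4.8}$$

Let $Q\in\mathcal F_2$. Since $Q$ is free and $\hat Q$ is not,
$$Y(\hat Q)\le\frac{m^*(\hat Q)}\delta\le\frac{m^*(Q)}\delta<Y(Q)\le\theta^{-n-1}Y(\hat Q). \tag{4.9}$$
All the quantities in (4.9) are therefore comparable. In particular,
$$Y(Q)\le c\min\{\mathbf M(y),\lambda\}\qquad\text{for every }y\in B_Q. \tag{4.10}$$
By (4.9), Lemma 2.5 applies on $B_{\hat Q}$ with $\Lambda=r_{\hat Q}Y(Q)$. Writing $S:=S(\sigma,B_Q)>0$, we obtain the reverse Hölder inequality $\|\sigma\|_{\bar q,B_Q}\le cS$. Define
$$Z_Q:=\{y\in B_Q:\ S/2\le|\sigma(y)|\le c_2S\}.$$
Splitting the average of $|\sigma|^\kappa$ over $B_Q$ according to the size of $|\sigma|$ gives
$$S^\kappa\le2^{-\kappa}S^\kappa+c\,c_2^{\kappa-\bar q}S^\kappa+c_2^\kappa S^\kappa\frac{|Z_Q|}{|B_Q|}.$$
Since $\bar q>\kappa$, a large choice of $c_2$ yields $|Q|\le c|Z_Q|$. Hence
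$$\mathsf S(\mathcal F_2)\le c\int_{B_4}\ \sum_{Q\in\mathcal F_2,\ y\in Z_Q}Y(Q)^\gamma\,dy .$$

Fix $y$. In the inner sum, $Y(Q)$ is comparable to $|\sigma(y)|/r_Q$, and each dyadic value of $r_Q$ occurs at most $c(n)$ times. The sum is therefore dominated by a geometric series whose terms all obey the bound (4.10). It is at most $c\min\{\mathbf M(y),\lambda\}^\gamma$. Together with (4.8), this proves the lemma. ∎

*Step 4: The level set estimate.*

**Lemma 4.4.** *For every $\lambda>0$, with $c=c(n,N,p,\gamma)$,*
$$|\{x\in B_1:f(x)>\lambda\}|\le c\int_{B_4}\min\Big\{\frac{|V|}\lambda,\frac{|V|^\gamma}{\lambda^\gamma}\Big\}dx+c\Big(\frac K\lambda\Big)^\gamma. \tag{4.11}$$

*Proof.* We may assume $V=0$ outside $B_4$. We use case (M), so that $\mathbf M=MV$. For $\epsilon>0$ put
$$\Psi(\lambda):=\int_{B_4}\min\Big\{\frac{|V|}\lambda,\frac{|V|^\gamma}{\lambda^\gamma}\Big\}dx+\Big(\frac K\lambda\Big)^\gamma+\frac\epsilon\lambda,\qquad[g]:=\sup_{\lambda>0}\frac{|\{|g|>\lambda\}|}{\Psi(\lambda)} .$$
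The last term in $\Psi$ ensures that $[f1_{B_2}]<\infty$. No constant below depends on $\epsilon$.

The function $\lambda\Psi(\lambda)$ is non-increasing, and $\lambda^\gamma\Psi(\lambda)$ is non-decreasing. Consequently, for $\alpha>0$,
$$[g_1+g_2]\le2^\gamma([g_1]+[g_2]),\qquad[\alpha g]\le\max\{\alpha,\alpha^\gamma\}[g].$$
Because $t<1$, we also have $[M_tg]\le c[g]$. Indeed,
$$|\{M_tg>\lambda\}|\le\frac c{\lambda^t}\int_{\{|g|>\lambda/2\}}|g|^tdx\le c[g]\Big(\Psi(\lambda/2)+\lambda^{-t}\int_{\lambda/2}^\infty s^{t-1}\Psi(s)\,ds\Big)\le c[g]\Psi(\lambda).$$

Split $V$ at height $\lambda$. Use the weak $(1,1)$ bounds for $\mathbf P_1$ and $M$ on the large part, and their $L^\gamma$-bounds on the small part. Since $\gamma>1$, this gives
$$[\mathbf P_1V]\le c,\qquad\int\min\{MV,\lambda\}^\gamma dx\le c\lambda^\gamma\Psi(\lambda).$$
By Lemma 4.3, $[\mathbf Y1_{B_2}]\le c(\eta)$. Clearly $[K1_{B_2}]\le c$.

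Take $\eta:=\min\{\eta_0,\omega^{1+\beta}\}$ and $\phi(\rho):=[f1_{B_\rho}]$. Then (4.1) gives
$$\phi(\rho)\le c\,\omega^\beta\phi(\rho')+c(\omega)(\rho'-\rho)^{-(n+1)\gamma},$$
where the first constant does not depend on $\omega$. Fix $\omega$ with $c\,\omega^\beta\le1/2$. Lemma 2.1 yields $\phi(1)\le c$, and we let $\epsilon\to0$. ∎

## 5. Theorems 1.1–1.3: approximation and proof

*Step 1: Passage to the limit.* By scaling we take $R=1$. Let $u$ be a SOLA, with approximations $u_h$ and $V_h$ on $B_4$. Then $\sigma_h:=a(Du_h)\to\sigma$ in $L^\kappa(B_4)$, and so $\sigma_1^\#\le\liminf_h(\sigma_h)_1^\#$ pointwise. By Fatou's lemma, the left hand side of (4.11) is lower semicontinuous along the sequence.

The function $s\mapsto\min\{s,s^\gamma\}$ is Lipschitz. Hence (4.11) holds for $u$ whenever $V\in L^1_{\rm loc}$. For a general measure it holds with the integral replaced by $|V|(\overline{B_4})/\lambda$.

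A weak solution $u\in W^{1,p}_{\rm loc}$ with measure datum is itself a SOLA. To see this, let $V_h$ be the mollifications of $V=-\operatorname{div}\sigma$, which converge to $V$ in $W^{-1,p'}(B)$. Let $u_h\in u+W_0^{1,p}(B)$ solve (1.1) with datum $V_h$. Monotonicity gives $u_h\to u$ in $W^{1,p}(B)$.

*Step 2: Proof of Theorem 1.1.* By Lemma 3.2 we may take $\gamma=2$ in (4.11). For $\lambda>K$ this gives (1.3), and for $\lambda\le K$ the bound is trivial. If $V\in L\log L(B_4)$, integrating (4.11) over $\lambda>1$ shows that $\sigma^\#_1\in L^1(B_1)$. The assertions about differentiability follow from (2.1).

*Step 3: Lebesgue and Lorentz estimates.* Let $1<\gamma<\gamma_1$, where $\gamma_1$ is a packing exponent. Multiply (4.11), written for $\gamma_1$, by $\lambda^{\gamma-1}$ and integrate over $\lambda>K$. Fubini's theorem gives
$$\int_{B_1}(\sigma_1^\#)^\gamma dx\le c\int_{B_4}|V|^\gamma dx+cK^\gamma .$$
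By (2.1), this proves (1.5).

For Lorentz spaces, put $D_i:=2^{i\gamma}|\{x\in B_4:|V|>2^i\}|$. At $\lambda=2^i$, the integral in (4.11), multiplied by $2^{i\gamma}$, is at most
$$c\sum_{j\in\mathbb Z}\min\{2^{j(1-\gamma)},2^{j(\gamma_1-\gamma)}\}D_{i+j}.$$
The kernel decays exponentially in both directions, so this convolution is bounded on $\ell^{\nu/\gamma}$ for every $0<\nu\le\infty$. Thus $V\in L(\gamma,\nu)$ implies $\sigma_1^\#\in L(\gamma,\nu)$.

Taking $V=0$ and using a covering argument, we also see that
$$\gamma_1\le\gamma_*\quad\text{for every packing exponent }\gamma_1. \tag{5.1}$$

*Step 4: Proof of Theorem 1.2.* Lemma 3.2(a) and (5.1) give $\gamma_*>2$. Lemma 3.2(b) and Step 3 show that (iii) implies (i), and they prove the Lorentz statement. Clearly (i) implies (ii).

Assume (ii). To prove (iii) we may suppose $\gamma>2$. We claim that, for every $p$-harmonic map and every ball $B=B_r$ compactly contained in its domain,
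$$\|D\tau\|_{\gamma,\frac18B}\le c\|D\tau\|_{2,B}. \tag{5.2}$$
If $E(\tau,B)\ge\frac12\eta_1S(\tau,B)$, then (ii) and Poincaré's inequality give
$$\|D\tau\|_{\gamma,\frac14B}\le\frac crS(\tau,B)\le\frac crE(\tau,B)\le c\|D\tau\|_{2,B}.$$
Otherwise (A2) applies with $z=(\tau)_B$. After scaling to $r=|z|=1$, we have $\frac12\le|\tau|\le\frac32$ on $\frac14B$. There each $D_kv$ solves a linear system whose coefficients $\partial a(Dv)$ are uniformly elliptic and, by (A1), uniformly Hölder continuous. Schauder estimates give $\sup_{\frac18B}|D^2v|\le c\|D^2v\|_{2,\frac14B}$. Since $|D^2v|$ and $|D\tau|$ are comparable on $\frac14B$, (5.2) follows.

By (5.2), Gehring's lemma [G, Chapter 6] and Lemma 3.1, the first inequality in (1.4) holds with an exponent larger than $\gamma$. Hence $\gamma<\gamma_*$.

*Step 5: Proof of Theorem 1.3.* By Lemma 3.2(a) and (5.1),
$$\gamma_*\ge\frac{2-s\vartheta}{1-s}\qquad\text{for all }s<s_*\text{ and all admissible }\vartheta .$$
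Let $s\uparrow s_*$ and $\vartheta\downarrow\kappa$. When $n=2$ and $N=1$, let $\vartheta\downarrow0$ instead. This gives the lower bounds. If $n<\gamma<\gamma_*$, Morrey's embedding gives $s_*\ge1-n/\gamma$, which proves the upper bound.

Let $p\ge2$. Under (1.6), Lemma 3.2(a) applies with every $s<1$, so $\gamma_*=\infty$. Conversely, $\gamma_*=\infty$ implies $s_*=1$. Then (1.6) follows because $a^{-1}$ is Hölder continuous with exponent $1/(p-1)$. The planar statement follows from (A4). ∎

## 6. Theorem 1.4

Take $R=1$, and assume first that $V\in\mathcal H^1$ is smooth and bounded. We use Section 4 in case (H), with $\gamma=2$ and $\kappa=1$.

The operator $M_t$ is bounded on $L^1$, because $t<1$. So we can fix $\omega$ such that
$$c_1\omega^\beta\|M_tg\|_{L^1}\le\tfrac12\|g\|_{L^1}\qquad\text{for all }g\in L^1.$$
Put $\eta:=\min\{\eta_0,\omega^{1+\beta}\}$. Lemma 4.2 then determines $\theta$, $\delta$ and $\bar q\in(1,n')$.

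In case (H) we have $\mathbf M\le c\mathbf P_{\bar q}V$, and Hölder's inequality gives $\mathbf P_1V\le\mathbf P_{\bar q}V$. By Lemma 2.3,
$$\|\mathbf M\|_{L^1}+\|\mathbf P_1V\|_{L^1}\le c\|V\|_{\mathcal H^1}.$$
Note that $\int_0^\infty\lambda^{-2}\min\{\mathbf M,\lambda\}^2d\lambda=2\mathbf M$. Dividing (4.7) by $\lambda^2$ and integrating over $\lambda>K$, we obtain
$$\int_{B_2}\mathbf Y\,dx\le c\|V\|_{\mathcal H^1}+cK .$$
Now integrate (4.1) over $B_\rho$:
$$\int_{B_\rho}f\,dx\le\frac12\int_{B_{\rho'}}f\,dx+c(\rho'-\rho)^{-n-1}\big(\|V\|_{\mathcal H^1}+K\big).$$
Lemma 2.1 yields
$$\int_{B_1}\sigma_1^\#\,dx\le c\|V\|_{\mathcal H^1}+cK. \tag{6.1}$$

For general $V\in\mathcal H^1$, use the approximation by mollification from Section 5, Step 1. The mollified data are smooth and bounded, and $\|V_h\|_{\mathcal H^1}\le\|V\|_{\mathcal H^1}$. By Fatou's lemma, (6.1) holds for $u$. The theorem now follows from (2.1). ∎

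## 7. Possible extensions

Three questions are not settled here.

The first is the value of $\gamma_*$ in general. By Theorem 1.2 this is now a question about the homogeneous system alone. For $p\ge2$, Theorem 1.3 shows that $\gamma_*=\infty$ is equivalent to (1.6).

The second is the range $p\le2-1/n$. There $Du$ need not be integrable, and the remainder in (4.4) would have to be truncated.

The third is the extension to general vector fields of Uhlenbeck type, $a(z)=g(|z|^2)z$. This would require versions of Lemmas 2.5 and 3.1 that are uniform over the rescalings of $g$.

## 8. Appendix: Basic facts about regularity

**(A1)** ([U, T, AF].) If $v$ is $p$-harmonic in $B=B_r$, then $v\in C^1$, and $v$ is smooth on $\{Dv\ne0\}$. There are $s_0\in(0,1)$ and $c$, depending only on $n,N,p$, such that
$$\sup_{\frac12B}|\tau|+r^{s_0}[\tau]_{C^{0,s_0}(\frac12B)}\le c\|\tau\|_{\kappa,B}.$$

**(A2)** There is $\eta_1=\eta_1(n,N,p)\in(0,1)$ with the following property. If $v$ is $p$-harmonic in $B$, $z\ne0$ and $\|\tau-z\|_{\kappa,B}\le\eta_1|z|$, then $|\tau-z|\le|z|/2$ in $\frac14B$.

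Indeed, suppose that $|\tau-z|>|z|/2$ at a point of $\frac14B$. By (A1), $|\tau-z|>|z|/4$ on a ball of radius $r/c$. This contradicts the hypothesis when $\eta_1$ is small.

**(A3)** ([CM2].) If $p>3/2$ and $u\in W^{1,p}_{\rm loc}$ solves (1.1) with $V$ smooth, then $\sigma\in W^{1,2}_{\rm loc}$. Note that $2-1/n\ge3/2$.

**(A4)** ([ATU]; see also [IM].) If $n=2$, $N=1$ and $p\ge2$, then $p$-harmonic functions satisfy the estimate in (1.6) with $\alpha=1/(p-1)$.
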